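\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newtheorem{mainthm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{probA}{Problem A}
\newtheorem*{probB}{Problem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{propex}[thm]{Proposition--Example}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title[Braid monodromy factorizations with few cusps]{Braid Monodromy Factorizations with Few Cusps and a Symplectic Hodge Index Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The symplectic isotopy theorem was recently proved for nodal plane curves. We show that a number of cusps linear in the degree makes it fail. For every even $d\ge58$ and all $\delta\ge0$, $\kappa\ge12d-144$ in Nori's range $2\delta+6\kappa<d^2$, there are infinitely many topologically distinct irreducible symplectic curves of degree $d$ with $\delta$ nodes and $\kappa$ cusps, none of them algebraic. We also prove that every symplectic generic covering of $\CP^2$ satisfies $2K^2\le(K\cdot L)^2$, and that the constant $2$ is optimal for every number of sheets. For three sheets and even $d\ge18$, the least number of cusps of the discriminant curve is exactly $9d/2-27$, whereas an algebraic curve needs $d^2/6$.
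\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $B\subset\CP^2$ be an irreducible curve of degree $d$ whose singular points are $\delta$ nodes and $\kappa$ ordinary cusps. If $B$ is algebraic, then its topology can be complicated only when $\delta+\kappa$ is of order $d^2$:
\begin{enumerate}
\item[(i)] if $2\delta+6\kappa<d^2$, then $\pi_1(\CP^2\setminus B)$ is cyclic (Nori \cite{N});
\item[(ii)] if $\frac{25}2\delta+18\kappa<d^2$, then all such curves lie in one irreducible family (see \cite{GS});
\item[(iii)] if $B$ is the discriminant curve of a generic covering $f:S\to\CP^2$ of degree $N$, then $\delta+\kappa\ge\frac{N-2}{2N}\,d^2$.
\end{enumerate}
Assertion (iii) is the Hodge index inequality $NK^2\le(K\cdot L)^2$. Here $K$ is the canonical class of $S$ and $L$ is the pullback of the class of a line.

The braid monodromy of $B$ is a factorization of the full twist,
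\begin{equation}\label{fact}
\Delta_d^2=\prod_j H_j^{k_j},\qquad k_j\in\{1,2,3\},
\end{equation}
in which the $H_j$ are positive half-twists, $\delta$ factors are squares and $\kappa$ factors are cubes. We call \eqref{fact} a \emph{cuspidal factorization}. Its \emph{type} is its class under Hurwitz moves and simultaneous conjugation. Kulikov and Teicher \cite{KT} proved that the type determines the pair $(\CP^2,B)$ up to diffeomorphism, and raised the problem of recognizing types. Every cuspidal factorization comes from a symplectic curve, and types correspond to symplectic isotopy classes \cite{Mo,AK,KK}. It is therefore natural to ask how much of (i)--(iii) follows from equation \eqref{fact} alone. The first of the following problems is the cuspidal case of the symplectic isotopy problem (cf.\ \cite{A2}).

\begin{probA}
For which $(d,\delta,\kappa)$ is every irreducible symplectic curve with these invariants isotopic to an algebraic one? For which are there only finitely many factorization types?
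\end{probA}

\begin{probB}
How few singular points can the discriminant curve of a symplectic generic covering have?
\end{probB}

For $\kappa=0$, Problem A has a positive answer. This is a recent theorem of Li, Li and Sun \cite{LLS}. Smooth curves had been treated by Siebert and Tian \cite{ST} for $d\le17$, and then by Gu in all degrees (see \cite{LLS}). Francisco obtained a positive answer for rational curves with $\kappa<d$ (see \cite{A2}). In the other direction, Moishezon \cite{Mo} found infinitely many types for one pair $(\delta,\kappa)$ in each degree $9p(p-1)$; see also \cite{ADK}. His curves satisfy $2\delta+6\kappa>d^2$, so they leave open whether (i) and (ii) have symplectic analogues.

Our first result shows that they do not.

\begin{mainthm}\label{T1}
Let $(d,\delta,\kappa)$ satisfy one of the following conditions:
\begin{enumerate}
\item[(a)] $d\ge58$ is even, $\delta\ge0$, $\kappa\ge12d-144$ and $2\delta+6\kappa<d^2$;
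\item[(b)] $d=d'+34$ and $\kappa=\kappa'+12d-144$, where $d'\ge4$ is even and $\Delta^2_{d'}$ has a cuspidal factorization with $\delta$ squares and $\kappa'$ cubes.
\end{enumerate}
Then there are irreducible symplectic curves $B_1,B_2,\dots$ of degree $d$, with exactly $\delta$ nodes and $\kappa$ cusps, such that the pairs $(\CP^2,B_m)$ are pairwise non-homeomorphic and the groups $\pi_1(\CP^2\setminus B_m)$ are non-abelian. In particular, there are infinitely many factorization types with these invariants. In case {\rm(a)}, no $(\CP^2,B_m)$ is homeomorphic to an algebraic pair.
\end{mainthm}

Thus, in even degree, both questions of Problem A have a negative answer in the whole of Nori's range, outside a strip of linear width. By (b), the same holds near every numerical type of even degree that occurs at all.

Part of (iii) does survive. The number $L^2=N$ has to be replaced by $2$, and the quadratic bound becomes linear.

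\begin{mainthm}\label{T2}
Let $f:S\to\CP^2$ be a generic covering of degree $N\ge3$, branched along an irreducible symplectic curve of degree $d$ with $\delta$ nodes and $\kappa$ cusps. Then
\[
2K^2\le(K\cdot L)^2,\qquad\text{equivalently}\qquad \delta+\kappa\ge3(N-2)\Bigl(d-\frac{3N}2\Bigr).
\]
For every $N\ge3$ and every even $d\ge16(N-2)$, there is such a covering with
\[
\delta=0,\qquad\kappa=\tfrac92(N-2)(d-3N+3).
\]
In particular, for no $N$ can the constant $2$ be replaced by a larger one.
\end{mainthm}

For three sheets we solve Problem B exactly. In this case there are no nodes.

\begin{mainthm}\label{T3}
Let $d\ge18$ be even and let $\kappa\le3d^2/16$. A symplectic curve of degree $d$ with $\kappa$ cusps which is the discriminant curve of a generic covering of degree $3$ exists if and only if
\[
\kappa\equiv0\pmod3\qquad\text{and}\qquad\kappa\ge\tfrac92d-27 .
\]
\end{mainthm}

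Since $d^2-6(\frac92d-27)=(d-9)(d-18)$, Nori's theorem gives the following.

\begin{cor}
For every even $d\ge20$ there is an irreducible symplectic curve $B$ of degree $d$, with $\frac92d-27$ cusps and no other singular points, such that $(\CP^2,B)$ is not homeomorphic to an algebraic pair.
\end{cor}

The first of these curves has degree $20$ and $63=3d+3$ cusps. It lies just outside the range $\kappa<3d$, in which equisingular deformations of pseudoholomorphic curves are automatically unobstructed \cite{Ba}. We do not decide Problem A in that range or in odd degree. For $N\ge4$, the two bounds of Theorem \ref{T2} differ asymptotically by a factor $3/2$.

Our curves are obtained by doubling the lines of an arrangement, as in the regeneration method of Moishezon and Teicher \cite{MT}. When there are too few cusps, the resulting expression for $\Delta_d^2$ contains negative half-twists. The key step, Lemma \ref{five}, cancels them against positive half-twists on other lines without creating singular points. It was suggested by the commutator identities used to produce arbitrarily long positive factorizations in mapping class groups \cite{BKM,BMV}. The idea of obtaining infinite families by conjugating part of a factorization is Moishezon's \cite{Mo}; see also \cite{ADK,Su}. For the lower bounds we push Taubes' canonical curve down to the plane and apply B\'ezout's theorem. The canonical curve was used earlier to restrict Lefschetz pencils, for instance in \cite{Sm,BMV}.

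The article is organized as follows. In Section 1 we recall the facts on symplectic curves that we need. Sections 2--5 develop the construction of factorizations from line arrangements, and Theorem \ref{T1} is proved in Section 6. In Sections 7 and 8 we study the canonical curve of a generic covering. Theorems \ref{T2} and \ref{T3} are proved in Section 9.

\section{Cuspidal symplectic curves and their factorizations}

We use the following notation:

$\omega$ is the Fubini--Study form on $\CP^2$;

$D$ is a closed disc with a base point on $\partial D$, and $Z\subset\operatorname{Int}D$ is a set of $d$ points;

$X_1,\dots,X_{d-1}$ are the standard generators of the braid group of $(D,Z)$;

$H(\alpha)$ is the positive half-twist along an arc $\alpha$ joining two points of $Z$.

\begin{defn}
\underline{Cuspidal symplectic curve}.
This is a compact set $B\subset\CP^2$ which, outside finitely many points, is a smooth symplectic surface. Near each of these points there must be smooth complex coordinates $(z,w)$, whose complex structure is tamed by $\omega$, in which $B$ is given by $w^2=z^2$ (a node) or $w^2=z^3$ (a cusp). In particular, all nodes are positive. The curve is \emph{irreducible} if its normalization is connected.
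\end{defn}

For every arc $\alpha$ there is a geometric base of $\pi_1(D\setminus Z)$ whose first two elements $a,b$ are the standard meridians in a thin disc around $\alpha$. The half-twist $H(\alpha)$ acts by $(a,b)\mapsto(aba^{-1},a)$ and fixes the other elements of the base. We call $a,b$ the \emph{meridians of $\alpha$}.

The next statement combines Moishezon's realization theorem with the Zariski--van Kampen theorem; see \cite{Mo,AK,KK}.

\begin{thm}\label{real}
Every cuspidal factorization $\Delta_d^2=\prod H(\alpha_j)^{k_j}$ is the braid monodromy factorization of a cuspidal symplectic curve $B$ of degree $d$, with one node for each square and one cusp for each cube. The components of $B$ correspond to the orbits in $Z$ of the group generated by the factors. The group $\pi_1(\CP^2\setminus B)$ is the quotient of $\pi_1(D\setminus Z)$ by the relation $\partial D=1$ and, for each $j$, the relation
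\[
a_j=b_j,\qquad a_jb_j=b_ja_j\qquad\text{or}\qquad a_jb_ja_j=b_ja_jb_j,
\]
according as $k_j=1,2$ or $3$. Here $a_j,b_j$ are the meridians of $\alpha_j$. At a singular point they generate the local fundamental group.
\end{thm}

A cuspidal symplectic curve without nodes is irreducible, since two components would have to meet.

\begin{defn}
\underline{The group $\bar\pi(B)$}.
This is the quotient of $\pi_1(\CP^2\setminus B)$ by the squares of all meridians.
\end{defn}

A homeomorphism of pairs takes meridians to meridians or their inverses. Hence $\bar\pi(B)$ is a topological invariant of $(\CP^2,B)$.

\begin{defn}
\underline{Generic covering}.
Let $B$ be irreducible. Let $\pi_1(\CP^2\setminus B)\to\Sigma_N$ be an epimorphism onto the symmetric group which takes meridians to transpositions. Assume that the two local meridians go to disjoint transpositions at each node, and to non-commuting transpositions at each cusp. The associated $N$-sheeted branched covering $f:S\to\CP^2$ is called \emph{generic}, and $B$ is its \emph{discriminant curve}.
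\end{defn}

For algebraic $B$ these are the generic morphisms of \cite{KT}; see \cite{Ku}. The relation $\partial D=1$ shows that $d$ is even.

\section{Labelled discs}

\begin{defn}
\underline{Labelling}.
A \emph{labelling} is a homomorphism $\theta$ from $\pi_1(D\setminus Z)$ to a group which takes meridians to involutions. The \emph{labels} of an arc $\alpha$ are the images $r,r'$ of its meridians. A factor $H(\alpha)^k$, $k\in\{1,2,3\}$, is \emph{compatible} with $\theta$ if $(rr')^k=1$. It is \emph{exact} if $rr'$ has order exactly $k$.
\end{defn}

The braid $H(\alpha)^k$ replaces $(r,r')$ by $((rr')^kr,(rr')^kr')$. So a factor is compatible if and only if it fixes $\theta$. If a braid carries $\theta$ to $\theta'$, then it carries an arc with given $\theta$-labels to an arc with the same $\theta'$-labels. Conjugation by this braid therefore turns factors which are compatible (exact) for $\theta$ into factors which are compatible (exact) for $\theta'$.

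From now on $d=2n$. We fix disjoint discs $D_1,\dots,D_n\subset\operatorname{Int}D$, each containing two points of $Z$, and call them \emph{pairs}. Let $h_i$ be the half-twist in $D_i$. Then $h_i^2$ is the Dehn twist about $\partial D_i$.

\begin{defn}
\underline{Paired labelling}.
The \emph{paired labelling} with labels $r_1,\dots,r_n$ is the labelling which is trivial on $\pi_1(D\setminus\bigcup\operatorname{Int}D_i)$ and takes the meridians in $D_i$ to the involution $r_i$.
\end{defn}

It exists for any involutions $r_i$. In the standard picture $h_i=X_{2i-1}$, and the standard geometric base goes to $(r_1,r_1,\dots,r_n,r_n)$.

Let $D'\subset D$ be a disc whose boundary misses all the $D_i$. Join $\partial D'$ to the base point outside the $D_i$. The restriction of a paired labelling to $D'$ is then the paired labelling with the same labels on the pairs contained in $D'$. Thus we may identify $D'$ with a standard disc, with its pairs in any order, and compute there.

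\begin{lem}\label{relabel}
Let $I\subset\{1,\dots,n\}$ and $i\notin I$, and let $g$ belong to the group generated by the $r_k$, $k\in I$. There is a braid which commutes with $h_j$ for all $j\notin I$, and which carries the paired labelling to the paired labelling with $r_i$ replaced by $gr_ig^{-1}$.
\end{lem}

\begin{proof}
It is enough to treat $g=r_k$. Take a disc $D'$ containing only $D_i$ and $D_k$, with base labelled $(r_i,r_i,r_k,r_k)$. The full twist on the first three points conjugates their labels by their product $r_k$. The result is $(r_kr_ir_k,r_kr_ir_k,r_k,r_k)$. This twist commutes with $h_i$, and it is supported away from the pairs outside $D'$.
\end{proof}

\begin{defn}
\underline{Factorization of weight $v$}.
Let $v\in\Z^n$. A \emph{factorization of weight $v$} for a paired labelling is an expression of
\[
\Delta_{2n}^2\,h_1^{-v_1}\cdots h_n^{-v_n}
\]
as a product of compatible factors. It is \emph{exact} if all its factors are exact.
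\end{defn}

Each $h_i$ is an exact factor, so we can always decrease the weight by appending such factors. A factorization of weight $0$ is a cuspidal factorization. By Theorem \ref{real} it defines a curve $B$, and the labelling descends to $\bar\pi(B)$. Suppose moreover that the factorization is exact and has no squares, and that the labels are transpositions generating $\Sigma_N$. Then $B$ is the discriminant curve of a generic covering of degree $N$.

\section{Factorizations for two pairs}

Let $n=2$. Put $x=X_1=h_1$, $y=X_2$ and $z=X_3=h_2$. For every paired labelling, the arc of $y$ has labels $r_1,r_2$.

\begin{propex}\label{two}
\leavevmode
\begin{enumerate}
\item[(a)] If $r_1=r_2$, then for every $\mu\in\Z$ there is an exact factorization of weight $(4+\mu,4-\mu)$ into four half-twists, one of which is $y$.
\item[(b)] If $r_1r_2$ has order $3$, then there is an exact factorization of weight $(1,1)$ into three cubes and one half-twist. One of the cubes is $y^3$.
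\item[(c)] If $r_1=r_2$, then there is a factorization of weight $(2,2)$ into four squares.
\end{enumerate}
\end{propex}

\begin{proof}
If $r_1=r_2$, then every factor is compatible and every half-twist is exact.

(a) Put $\varphi=y\cdot(xz)y(xz)^{-1}$, a product of two half-twists. The Garside element is $\Delta_4=yxzy\cdot xz=\varphi x^2z^2$, and conjugation by it interchanges $x$ and $z$. Hence $\varphi x=z\varphi$, $\varphi z=x\varphi$ and $\Delta_4^2=\varphi^2x^4z^4$. It follows that
\[
\Delta_4^2\,x^{-4-\mu}z^{-4+\mu}=\varphi\cdot\varphi x^{-\mu}z^{\mu}=\varphi\cdot(z^{-\mu}\varphi z^{\mu}).
\]

(b) Put $\beta=yx^2y$. It commutes with $x$, and we have $\Delta_3^2=x^2\beta$ and $\Delta_4^2=x^2\beta z\beta z$. Therefore
\[
\Delta_4^2\,x^{-1}z^{-1}=(x\beta^2)\cdot(\beta^{-1}z\beta).
\]
In the braid group on three strings, $y^3x$ is conjugate to $y^2xy=(yx)^2$. So $(y^3x)^3=\Delta_3^4$, and
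\[
x\beta^2=\Delta_3^4x^{-3}=y^3\cdot(xy^3x^{-1})\cdot(x^2y^3x^{-2}).
\]
These three cubes are exact, because $y^3$ is exact and $x$ fixes the labelling. The braids $\Delta_4^2$ and $z$ also fix the labelling. Hence so does the half-twist $\beta^{-1}z\beta$, which is therefore exact.

(c) We have $\Delta_4^2x^{-2}z^{-2}=\beta\cdot z\beta z^{-1}$ and $\beta=y^2\cdot(y^{-1}x^2y)$.
\end{proof}

\begin{rem}
The identity for $x\beta^2$ is the regeneration of a tangency into three cusps \cite{MT}.
\end{rem}

\section{Factorizations associated to line arrangements}

By an \emph{arrangement} we mean a set of pairwise non-parallel lines $\ell_1,\dots,\ell_n$ in $\C^2$. Its \emph{points} are the intersection points of the lines. Let $k_i$ be the number of points on $\ell_i$. We attach the pair $D_i$, with its label, to the line $\ell_i$.

The following is the generalized lantern relation of \cite{H}.

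\begin{lem}\label{lantern}
For each point $p$ of the arrangement there is a disc $D_p\subset D$, whose boundary misses the pairs and which contains exactly the pairs $D_i$ with $p\in\ell_i$, such that for a suitable order of the points
\[
\Delta_{2n}^2=\prod_pT_p\cdot\prod_ih_i^{2-2k_i}.
\]
Here $T_p$ is the Dehn twist about $\partial D_p$, that is, the full twist of $D_p$.
\end{lem}

\begin{proof}
The braid monodromy of the arrangement expresses the full twist in the pure braid group on $n$ strings as a product of Dehn twists $T_p$. The curve of $T_p$ encloses exactly the strings of the lines through $p$. Replace the $n$ marked points by small discs $D_i$. In the mapping class group of $D\setminus\bigcup\operatorname{Int}D_i$, the relation then holds up to a product $\prod h_i^{2c_i}$ of boundary twists. Fill in all the holes except the $i$-th. In the mapping class group $\Z$ of the resulting annulus we obtain $1=k_i+c_i$.
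\end{proof}

\begin{prop}\label{glue}
Suppose that for each point $p$ we are given a factorization of weight $v^p$ for the labels of the lines through $p$. Place it in $D_p$. The product of these factorizations is a factorization of weight $v$ in $D$, where
\begin{equation}\label{weight}
v_i=2+\sum_{p\in\ell_i}(v_i^p-2).
\end{equation}
\end{prop}

\begin{proof}
The $h_i$ commute with each other and with all the $T_p$. So Lemma \ref{lantern} gives
\[
\prod_p\Bigl(T_p\prod_{\ell_i\ni p}h_i^{-v_i^p}\Bigr)=\Delta_{2n}^2\prod_ih_i^{-v_i}.
\]
A factor which is compatible, or exact, in $D_p$ has the same property in $D$.
\end{proof}

\section{Multiple points and the transfer of weight}

Suppose that we use two labels $s,t$, with $st$ of order $3$, on $a$ and $b$ lines in general position, and that we use exact factorizations. By Proposition--Example \ref{two} and \eqref{weight}, the weights of the $s$-lines have sum $a(2a-b)$. So they can all be non-negative only if $b\le2a$. Part (a) of Proposition--Example \ref{two} moves weight only between lines with the same label. The next lemma moves it between lines with different labels.

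Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$.

\begin{lem}\label{five}
Let five pairs have labels $s,s,t,t,t$, where $st$ has order $3$. Let $D_i$ have label $s$ and let $D_j$ have label $t$. For every $\mu\in\Z$ there is an exact factorization of weight $\mu(e_i-e_j)$ with $18$ cubes and no squares.
\end{lem}

\begin{proof}
First change the label of $D_j$ to $s$, so that there are three labels $s$ and two labels $t$. Take five lines in general position. At the six points where the labels differ, use Proposition--Example \ref{two}(b). At the other four points use part (a), with weight $(4+\mu,4-\mu)$ at $\ell_i\cap\ell_j$ and weight $(4,4)$ elsewhere.

By \eqref{weight}, the three $s$-lines get weights $4+\mu$, $4-\mu$ and $4$, and the two $t$-lines get weight $1$. Decreasing the weight, we obtain an exact factorization of $\Delta_{10}^2h_i^{-\mu}h_j^{\mu}$ for the changed labelling.

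The three pairs other than $D_i,D_j$ have labels $s,t,t$, and $s$ is conjugate to $t$ in the group $\langle s,t\rangle$. By Lemma \ref{relabel}, some braid commuting with $h_i$ and $h_j$ changes the label of $D_j$ back to $t$. Conjugate all the factors by this braid. They become exact for the original labelling, and their product does not change.
\end{proof}

\begin{lem}\label{three}
Let three pairs have labels $s,t,t$, where $st$ has order $3$. There is an exact factorization of weight $0$ with $9$ cubes and no squares.
\end{lem}

\begin{proof}
Take three lines in general position with labels $s,t,sts$, and use Proposition--Example \ref{two}(b) at all three points. By \eqref{weight} the weight is $0$. Now change the label $sts$ to $t$ by Lemma \ref{relabel}.
\end{proof}

Let
\[
W=\langle s,t,u\mid s^2=t^2=u^2=(st)^3=(tu)^3=(us)^3=1\rangle
\]
be the affine Weyl group of type $A_2$. It is the semidirect product of the root lattice $\Z^2$ and $\Sigma_3$. The element $\rho=sus\cdot t$ is the translation by a root. For $m\ge1$, the element $\rho^mt$ is a reflection, and so it is conjugate to $t$. The roots form one orbit of $\Sigma_3$ and span the lattice. Hence
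\[
W_m=W/\langle\!\langle\rho^m\rangle\!\rangle\cong(\Z/m)^2\rtimes\Sigma_3
\]
is a non-abelian group of order $6m^2$. In it, $st$, $tu$ and $us$ still have order $3$.

\begin{lem}\label{six}
Let $\theta$ be the paired labelling with labels $s,s,t,t,u,u\in W$, and let $\theta_m$ be the induced labelling in $W_m$. There is a factorization of weight $0$ for $\theta_m$, with $36$ cubes and no squares, in which one factor is a half-twist whose arc has $\theta$-labels $t$ and $\rho^mt$.
\end{lem}

\begin{proof}
Take six lines in general position. Use weight $(4,4)$ at the three points with equal labels, and weight $(1,1)$ at the other twelve. By \eqref{weight} this gives a factorization $F$ of weight $0$ for $\theta_m$.

Let $\theta'$ be the paired labelling with labels $s,s,t,\rho^mt,u,u\in W$. It also induces $\theta_m$. The factor $y$ of $F$ at the common point of the two $t$-lines has $\theta'$-labels $t$ and $\rho^mt$. By Lemma \ref{relabel}, some braid carries $\theta'$ to $\theta$, and this braid fixes $\theta_m$. Conjugating $F$ by it gives the required factorization.
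\end{proof}

\begin{defn}
\underline{Equipped arrangement}.
This is a labelled arrangement in which the product of any two different labels has order $3$, and in which every point is assigned one of the following types.
\[
\begin{array}{c|c|c|c|c|c|c}
\text{type}&\text{labels}&\text{source}&\text{weight}&\text{squares}&\text{cubes}&\text{loss}\\ \hline
2a&t,t&\ref{two}\text{(a)}&(4+\mu,4-\mu)&0&0&0\\
2b&s,t&\ref{two}\text{(b)}&(1,1)&0&3&0\\
2c&t,t&\ref{two}\text{(c)}&(2,2)&4&0&4\\
3&s,t,t&\ref{three}&0&0&9&6\\
5&s,s,t,t,t&\ref{five}&\mu(e_i-e_j)&0&18&14\\
6&s,s,t,t,u,u&\ref{six}&0&0&36&0\\
*&t,\dots,t&\text{see below}&0&\delta'&\kappa'&2{n'}^2
\end{array}
\]
Type $6$ is used only for the generators of $W_m$. In the other rows, $s$ and $t$ stand for any two different labels. A point of type $*$ lies on $n'\ge2$ lines with the same label. It carries an arbitrary cuspidal factorization of $\Delta^2_{2n'}$ with $\delta'$ squares and $\kappa'$ cubes; such a factorization is automatically compatible.
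\end{defn}

The \emph{loss} of a point $p$ is computed as follows. The point contributes $\sum_i(v_i^p-2)$ to the sum of the weights \eqref{weight}. If the lines through $p$ were instead in general position, with points of types $2a$ and $2b$, then every two of them would contribute $4$ if their labels are equal and $-2$ otherwise. The loss is the second contribution minus the first. For type $5$, for example, it is $(4\cdot4-2\cdot6)-(-10)=14$.

Note that a point of type $5$ or $6$ has as many cubes as its lines would give in general position. A point of type $3$ has three more.

\begin{defn}
\underline{Transfer graph}.
Its vertices are the lines. Each point of type $2a$ gives an edge joining its two lines. Each point of type $5$ gives an edge joining one chosen $s$-line $\ell_i$ and one chosen $t$-line $\ell_j$ through it.
\end{defn}

\begin{prop}\label{balance}
Let an equipped arrangement have $a_r$ lines with label $r$. Put
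\[
E=2\sum_ra_r^2-2\sum_{\{r,r'\}}a_ra_{r'}-(\text{sum of the losses}),
\]
where the second sum is over unordered pairs of different labels. If the transfer graph is connected, then Proposition \ref{glue} gives a factorization of any weight $v$ with $\sum v_i=E$. In particular, if $E\ge0$, there is a factorization of weight $0$ whose squares and cubes are those listed in the table. It is exact if only the types $2a$, $2b$, $3$ and $5$ occur.
\end{prop}

\begin{proof}
Summing \eqref{weight} gives
\[
\sum v_i=2n+4\sum_r\binom{a_r}2-2\sum_{\{r,r'\}}a_ra_{r'}-(\text{sum of the losses})=E.
\]
Changing the parameter $\mu$ on an edge $\ell_i\ell_j$ adds an arbitrary multiple of $e_i-e_j$ to $v$. For a connected graph, these vectors generate the lattice of all integer vectors with sum zero. If $E\ge0$, choose all $v_i\ge0$ and then decrease the weight to $0$.
\end{proof}

\section{Infinite families of factorization types}

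In this section we prove Theorem \ref{T1}. Fix $m\ge1$. The labels are $s,t,u\in W_m$.

\emph{Step I. The arrangement.}
Put $b=d/2-8$. Take four $s$-lines, four $u$-lines and $b$ $t$-lines. We require the following points, on pairwise disjoint sets of lines:
\begin{itemize}
\item a point of type $6$ with labels $s,s,t,t,u,u$;
\item a point of type $5$ with labels $s,s,t,t,t$;
\item a point of type $5$ with labels $u,u,t,t,t$;
\item in case (b) only, a point of type $*$ on $n'=d'/2$ $t$-lines, carrying the given factorization.
\end{itemize}
Otherwise the lines are general, so that all the other points are double. In case (a) we have $b\ge21$, and in case (b) we have $b=n'+9$. So in both cases there is a $t$-line $\ell$ through none of the listed points.

Double points with different labels get type $2b$. Those with equal labels get type $2a$, with the following exception in case (a). Write $\delta=4q+\varepsilon$ with $0\le\varepsilon\le3$. We give type $2c$ to $q$ of the double points at which two $t$-lines other than $\ell$ meet. There are $\binom{b-1}2-7$ such points, and this is enough, because
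\[
4q\le\delta\le\frac{d^2}2-3(12d-144)\le\frac{d^2}2-19d+152=4\Bigl(\binom{b-1}2-7\Bigr).
\]

The points of type $2a$ connect all lines with the same label. Indeed, every other $t$-line is joined to $\ell$. Each $s$-line through the point of type $6$ is joined to both of the remaining $s$-lines, and likewise for $u$. The two points of type $5$ then make the transfer graph connected.

\emph{Step II. The factorization.}
The points of types $2b$, $5$ and $6$ give
\[
\kappa_0=3(4b+4b+16)=12d-144
\]
cubes. Moreover, $2\sum a_r^2-2\sum a_ra_{r'}=2(b-4)^2$.

In case (b), we get $E=2(n'+5)^2-28-2{n'}^2=20n'+22$. This is at least $n=n'+17$. By Proposition \ref{balance} we may take all $v_i\ge1$. We append $v_i$ factors $h_i$ for each $i$.

In case (a), we get $E=2(b-4)^2-28-4q=d^2/2-24d+260-4q$. Hence
\[
E-n-2\varepsilon-3(\kappa-\kappa_0)=\Bigl(\frac{d^2}2-\delta-3\kappa\Bigr)+\frac{23}2d-172-\varepsilon>0 .
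\]
Take $v_2=\dots=v_n=1$, so that $v_1\ge1+2\varepsilon+3(\kappa-\kappa_0)$. We append $h_2,\dots,h_n$ and $h_1^{v_1}$. The last braid is written as a product of $\varepsilon$ squares, $\kappa-\kappa_0$ cubes, and at least one single factor $h_1$.

In both cases we obtain a cuspidal factorization of $\Delta_d^2$ with $\delta$ squares and $\kappa$ cubes. It is compatible with the labelling, and every $h_i$ occurs in it as a factor. Let $B_m$ be the curve given by Theorem \ref{real}.

For any two of the three labels there is a point of type $2b$ with these labels. So the factors $h_i$, the factors $y$ at points of type $2a$, and the factors $y^3$ at points of type $2b$ generate a group which is transitive on $Z$. Hence $B_m$ is irreducible.

\emph{Step III. The group $\bar\pi(B_m)$.}
The labelling gives an epimorphism $\bar\pi(B_m)\to W_m$. To obtain its inverse, regard the quotient map $\pi_1(D\setminus Z)\to\bar\pi(B_m)$ as a labelling, and read off the relations of Theorem \ref{real}.

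The factors $h_i$ show that this labelling is paired. The factors $y$ at points of type $2a$ show that all $s$-lines have the same label $\bar s\in\bar\pi(B_m)$. In the same way we obtain $\bar t$ and $\bar u$. The factors $y^3$ give
\[
(\bar s\bar t)^3=(\bar t\bar u)^3=(\bar u\bar s)^3=1.
\]
So the quotient map is the paired labelling with labels in $W$, followed by an epimorphism $W\to\bar\pi(B_m)$. The distinguished half-twist of Lemma \ref{six} shows that $t$ and $\rho^mt$ have the same image. Hence this epimorphism factors through $W_m$, and
\[
\bar\pi(B_m)\cong W_m .
\]

These groups are non-abelian and have different orders. So the pairs $(\CP^2,B_m)$ are pairwise non-homeomorphic, and their factorization types are different. A homeomorphism of pairs preserves irreducibility and the numbers $d,\delta,\kappa$. The last assertion of the theorem therefore follows from Nori's theorem (i). \qed

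\section{Almost complex structures on generic coverings}

Let $f:S\to\CP^2$ be a generic covering of degree $N$ with discriminant curve $B$. The next two lemmas are variants of known constructions (cf.\ \cite{Si,A1}). We include proofs of the forms that we need.

\begin{lem}\label{J}
There is an $\omega$-tame almost complex structure $J$ on $\CP^2$ which is integrable near $B$ and for which $B$ is a complex curve.
\end{lem}

\begin{proof}
In small balls around the singular points we use the given complex coordinates.

At a smooth point of $B$, consider the tame complex structures on the tangent space which preserve $TB$. In the splitting $TB\oplus TB^\omega$ they are block triangular. Scaling the off-diagonal block to zero shows that they form a contractible space. So the structures in the balls extend to a tame complex structure on $T\CP^2|_B$ which preserves $TB$.

Remove smaller balls from $B$, obtaining a Riemann surface $B^\circ$. Over the boundary annuli of $B^\circ$ there are holomorphic tubular neighbourhoods, given by $(\tau,\zeta)\mapsto(\tau,\pm\tau+\zeta)$ at a node and $(\tau,\zeta)\mapsto(\tau^2,\tau^3+\zeta)$ at a cusp. Extend from these annuli to $B^\circ$, in this order, the $\bar\partial$-operator of the normal bundle, the complex complement to $TB$, and the tubular neighbourhood tangent to this complement.

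Every $\bar\partial$-operator on a line bundle over a Riemann surface is integrable. So we obtain a complex structure near $B$. It is tame along $B$, and hence in a smaller neighbourhood. After shrinking the neighbourhood once more, it extends to a tame structure on $\CP^2$, since the space of tame structures at a point is contractible.
\end{proof}

Away from $B$, we lift $J$ to $S$. Near $B$, the local monodromy identifies the covering with a disjoint union of biholomorphisms and of the standard holomorphic maps
\begin{equation}\label{models}
(\xi,\zeta)\mapsto(g(\xi,\zeta),\zeta),\qquad g=\xi^2\quad\text{or}\quad g=\xi^3+\xi\zeta .
\end{equation}
The first occurs once over a smooth point and twice over a node. The second occurs once over a cusp (see \cite{Ku}). Thus $S$ is a closed connected $4$-manifold with a smooth almost complex structure $\tilde J$, integrable near $f^{-1}(B)$, and $f$ is pseudoholomorphic. The ramification curve $R$, given locally by $\partial_\xi g=0$, is smooth, and $R\to B$ is the normalization.

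\begin{lem}\label{form}
The structure $\tilde J$ is tamed by a symplectic form.
\end{lem}

\begin{proof}
Cover $R$ by finitely many charts \eqref{models}. Choose functions $\chi_a\ge0$ supported in them, with $\sum\chi_a>0$ on $R$, and put
\[
\eta_1=\sum_ai\partial\bar\partial\bigl(\chi_a|\partial_\xi g_a|^2\bigr).
\]
At points of $R$ this form equals $\sum_a\chi_a\,i\,d(\partial_\xi g_a)\wedge\overline{d(\partial_\xi g_a)}$. So there it is non-negative on all complex lines, and positive on those transverse to $R$.

The line $\ker df$ is transverse to $R$, except at the points over the cusps. For each such point add a small positive multiple of $i\partial\bar\partial(\chi|\xi|^2)$, where $\chi$ is a cut-off function equal to $1$ near the point. This gives an exact form $\eta$ which is positive on $\ker df$ at every point of $R$.

On the unit tangent bundle of $S$, the function $f^*\omega(v,\tilde Jv)$ is non-negative and vanishes only on $\ker df$. By compactness, the closed form $f^*\omega+\varepsilon\eta$ tames $\tilde J$ for small $\varepsilon>0$.
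\end{proof}

Let $K=-c_1(S,\tilde J)$, and let $L$ be the pullback of the class of a line. We identify homology and cohomology by Poincar\'e duality.

\begin{lem}\label{num}
We have $R=K+3L$, $L^2=N$, $R\cdot L=d$, $K\cdot L=d-3N$, and
\[
R^2=\frac{d^2}2-\delta-\kappa,\qquad K^2=\frac{d^2}2-6d+9N-\delta-\kappa .
\]
If $N=3$, then $\delta=0$ and $3$ divides $\kappa$.
\end{lem}

\begin{proof}
The complex Jacobian of $f$ vanishes transversally along $R$, so $R=K+3L$. The adjunction formulas for $R$ and for $B$ give
\[
2R^2-3d=2g(R)-2=d^2-3d-2\delta-2\kappa .
\]
This proves the displayed identities.

If $N=3$, there are no disjoint transpositions, so $\delta=0$. Counting preimages, we find the Euler characteristic
\[
e(S)=9-e(B)-\kappa=9+d^2-3d-3\kappa.
\]
With $d=2n$ this gives $K^2+e(S)=36+6n(n-3)-4\kappa$. On a closed almost complex $4$-manifold, $K^2+e$ is divisible by $12$. Hence $3$ divides $\kappa$.
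\end{proof}

\section{The canonical curve and its image in the plane}

Throughout this section we assume that $b^+(S)>1$. We use the following theorem of Taubes \cite{T}; for the formulation with tame structures see \cite{Mc}.

\begin{thm}\label{taubes}
On a closed symplectic $4$-manifold with $b^+>1$, and for every tame almost complex structure, the canonical class is represented by a finite (possibly empty) sum $\sum m_CC$ of distinct irreducible pseudoholomorphic curves with positive integer multiplicities.
\end{thm}

We also use positivity of intersections and the adjunction formula for pseudoholomorphic curves \cite[\S2.6 and Appendix E]{MS}.

Fix such a representative $K=\sum m_CC$ for $\tilde J$. Each $C$ maps onto an irreducible $J$-holomorphic curve $\Gamma$, and
\[
1\le\deg\Gamma\le L\cdot C\le L\cdot K<d .
\]
Since $B$ is irreducible, $\Gamma\cap B$ is finite. The set $f^{-1}(\Gamma)$ is a finite union of irreducible pseudoholomorphic curves, because $f$ is an unramified covering away from $B$ and a finite holomorphic map near $B$. Let $f^*\Gamma$ be the sum of these curves, each taken once. It represents the class $(\deg\Gamma)L$.

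\begin{lem}\label{bir}
Let $\gamma=\deg\Gamma$. If a component $C$ of $f^{-1}(\Gamma)$ has degree one over $\Gamma$, then $C^2+R\cdot C\le\gamma^2$.
\end{lem}

\begin{proof}
The curves $C$ and $\Gamma$ have the same normalization, of genus $g$ say. Write $\operatorname{sing}(\cdot)$ for the sum of the local delta invariants of a curve. By adjunction,
\[
C^2+K\cdot C=2g-2+2\operatorname{sing}(C),\qquad\gamma^2-3\gamma=2g-2+2\operatorname{sing}(\Gamma).
\]
Since $R\cdot C=K\cdot C+3\gamma$, we have to show that $\operatorname{sing}(C)\le\operatorname{sing}(\Gamma)$. We check this over each point of $\Gamma$.

Over a point outside $B$, the map $f$ identifies the germs of $C$ with disjoint sets of branches of $\Gamma$. The delta invariant of $\Gamma$ is the sum of their delta invariants and of their mutual intersection numbers, which are positive. Over a point of $B$ the structures are integrable. There $f_*\mathcal O_C$ lies between $\mathcal O_\Gamma$ and its normalization, and the inequality follows again.
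\end{proof}

\begin{defn}
\underline{Layers}.
For a curve $\Gamma$ as above and an integer $l\ge1$, let $A_{\Gamma,l}$ be the sum of the curves $C$ over $\Gamma$ with $m_C\ge l$, each taken once. The non-zero $A_{\Gamma,l}$, indexed by $(\Gamma,l)$, are the \emph{layers} of $K$. The \emph{rank} of a layer is its total degree over $\Gamma$.
\end{defn}

The class $K$ is the sum of the layers, and the layers over one curve $\Gamma$ are nested. A layer $A$ of rank $k$ over $\Gamma$ satisfies $L\cdot A=k\deg\Gamma$.

\begin{lem}\label{bez}
Let $A$ and $A'$ be layers, possibly equal, of ranks $k\le k'$. Then
\[
A\cdot A'\le\frac{(L\cdot A)(L\cdot A')}{k'} .
\]
\end{lem}

\begin{proof}
Let $A$ and $A'$ lie over $\Gamma$ and $\Gamma'$. The effective cycle $f^*\Gamma'-A'$ has no component in common with $A$. This is clear if $\Gamma\ne\Gamma'$, and if $\Gamma=\Gamma'$ it holds because $A\subset A'$. Hence $A\cdot A'\le A\cdot f^*\Gamma'=(L\cdot A)\deg\Gamma'$.
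\end{proof}

Write $K=P+Q$, where $P$ is the sum of the layers of rank one and $Q$ is the sum of the others. Put $p=L\cdot P\ge0$ and $q=L\cdot Q\ge0$.

Expand $P^2$ over ordered pairs of indices $(\Gamma,l)$. Apply Lemma \ref{bir} to the diagonal terms and Lemma \ref{bez} to the others. For $P\cdot Q$ and $Q^2$, apply Lemma \ref{bez} with $k'\ge2$. We obtain
\begin{equation}\label{PQ}
P^2\le p^2-R\cdot P,\qquad P\cdot Q\le\frac{pq}2,\qquad Q^2\le\frac{q^2}2 .
\end{equation}

\begin{prop}\label{hodge}
$2K^2\le(K\cdot L)^2$.
\end{prop}

\begin{proof}
Since $R\cdot P=P^2+P\cdot Q+3p$, the first inequality of \eqref{PQ} reads $2P^2+P\cdot Q\le p^2-3p$. Hence
\[
2K^2=(2P^2+P\cdot Q)+3P\cdot Q+2Q^2\le p^2-3p+\tfrac32pq+q^2\le(p+q)^2 . \qedhere
\]
\end{proof}

\begin{prop}\label{triple}
If $N=3$, then $\kappa\ge3\nu(d/2-\nu)$ for some integer $\nu$ with $3\le\nu\le d/3$.
\end{prop}

\begin{proof}
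We first show that there is no layer of rank two. Suppose that $A$ is such a layer, over a curve $\Gamma$ of degree $\gamma$. Then $C=f^*\Gamma-A$ is irreducible and has degree one over $\Gamma$.

Every layer $A'$ satisfies $A'\cdot C\ge0$. Indeed, if $C$ is a component of $A'$, then $A'=f^*\Gamma$ because the layers are nested, and so $A'\cdot C=\gamma^2$. Using Lemma \ref{bir}, we get
\[
K\cdot C\ge A\cdot C=\gamma^2-C^2\ge R\cdot C=K\cdot C+3\gamma,
\]
which is impossible.

Thus every layer in $Q$ is a full preimage, and $Q=(\nu-3)L$ for an integer $\nu\ge3$. Therefore $R=P+\nu L$ and $p=d-3\nu\ge0$. By \eqref{PQ},
\[
R\cdot P=P^2+\nu p\le p^2-R\cdot P+\nu p .
\]
It follows that
\[
\frac{d^2}2-\kappa=R^2=R\cdot P+\nu d\le\frac{(d-3\nu)(d-2\nu)}2+\nu d=\frac{d^2}2-3\nu\Bigl(\frac d2-\nu\Bigr). \qedhere
\]
\end{proof}

\section{Discriminant curves with few singular points}

\begin{proof}[Proof of Theorem \ref{T2}]
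If $b^+(S)>1$, the inequality is Proposition \ref{hodge}. If $b^+(S)=1$, the intersection form is negative definite on $L^\perp$, so $K^2\le(K\cdot L)^2/N\le(K\cdot L)^2/2$. The two forms of the inequality are equivalent by Lemma \ref{num}.

For the examples, put $M=N-2$ and $b=d/2-3M\ge5M$. Take $b$ lines with label $(1\,2)\in\Sigma_N$, and three lines with label $(2\,j)$ for each $j=3,\dots,N$. These transpositions generate $\Sigma_N$, and the product of any two of them has order $3$.

For each $j$, let two of the $(2\,j)$-lines and three of the $(1\,2)$-lines pass through a point of type $5$. Use disjoint sets of lines for different $j$. Let all the other points be double, of types $2a$ and $2b$. For each label, some line with that label passes only through double points. It is joined in the transfer graph to all the other lines with that label. So, with the edges of type $5$, the transfer graph is connected. Since $b\ge5M$,
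\[
E=2b^2+18M-6Mb-9M(M-1)-14M\ge11M^2+13M>0 .
\]

Proposition \ref{balance} gives an exact cuspidal factorization without squares. Its number of cubes is
\[
3\Bigl(3Mb+9\binom M2\Bigr)=\tfrac92(N-2)(d-3N+3).
\]
This defines the required covering. For fixed $N$, Lemma \ref{num} shows that $K^2/(K\cdot L)^2\to\frac12$ as $d\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Necessity.}
By Lemma \ref{num}, $3$ divides $\kappa$. If $b^+(S)=1$, then $R^2\le d^2/3$, that is, $\kappa\ge d^2/6$. If $b^+(S)>1$, we use Proposition \ref{triple}. The function $3\nu(d/2-\nu)$ is concave, and its values at $\nu=3$ and $\nu=d/3$ are $\frac92d-27$ and $d^2/6$. For $d\ge18$ the first value does not exceed the second. So $\kappa\ge\frac92d-27$ in both cases.

\emph{Sufficiency.}
Put $n=d/2\ge9$ and $c=\kappa/3$, so that $3(n-3)\le c\le n^2/4$. Let $a$ be the largest integer with $a\le n/2$ and $a(n-a)\le c$. Put $b=n-a$ and $j=c-ab$. Then $a\ge3$ and $b\ge5$. If $a=\lfloor n/2\rfloor$, then $j=0$. Otherwise $c<(a+1)(b-1)$, so $j\le b-a-2$. In either case $0\le j\le b-5$.

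Take lines $\ell_1,\dots,\ell_a$ with label $s=(2\,3)$ and lines $\ell'_1,\dots,\ell'_b$ with label $t=(1\,2)$. Let $\ell_1,\ell_2,\ell'_1,\ell'_2,\ell'_3$ pass through a point of type $5$, and let $\ell'_4$ be general. For $k=4,\dots,j+3$ in turn, let $\ell'_{k+1}$ be a general line through $\ell'_k\cap\ell_1$ if $k$ is even, and through $\ell'_k\cap\ell_2$ if $k$ is odd. Each step turns one double point into a triple point, to which we give type $3$. Choose the remaining lines generally, and give the double points the types $2a$ and $2b$.

In the transfer graph, $\ell_3$ is joined to all the other $s$-lines. Each of $\ell'_1,\ell'_2,\ell'_3$ is joined to each $\ell'_k$ with $k\ge4$. The point of type $5$ joins the two labels. So the graph is connected. Since $a^2-ab+b^2\ge\frac34b^2$,
\[
E=2(a^2-ab+b^2)-14-6j\ge\tfrac32b^2-6b+16>0 .
\]
Proposition \ref{balance} gives an exact cuspidal factorization with no squares and $3ab+3j=\kappa$ cubes. The corresponding curve is the discriminant curve of a generic covering of degree $3$.
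\end{proof}

\begin{rem}
The construction needs three $s$-lines. Two of them pass through the point of type $5$, only one of these two receives weight there, and the third line passes weight on to the other. The same number $3$ appears in Proposition \ref{triple}, where it comes from the canonical class of $\CP^2$. This is why the two bounds meet.
\end{rem}

\end{document}
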